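# Tolerant Testing of Dense Graphs and Constraint Systems with Random Pivots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the query complexity of tolerant bipartiteness testing in the dense graph model. For every fixed $0<\gamma\le 1/20$, distinguishing graphs that are $\varepsilon$-close to bipartite from graphs that are $(1+\gamma)\varepsilon$-far takes $\Theta(\varepsilon^{-2})$ adjacency queries. The best previous tester used $\tilde O(\varepsilon^{-3})$ queries and needed a ratio above two. For every dense constraint system, we show that $\tilde O(\varepsilon_2/(\varepsilon_2-\varepsilon_1)^2)$ random variables separate value $\varepsilon_1$ from value $\varepsilon_2$, which is optimal up to logarithms. Part of the analysis resembles the residual-driven pivoting of randomly pivoted Cholesky. As an application, we show that tolerance raises the cost of testing bipartiteness by a factor of exactly $\Theta(\varepsilon^{-1/2})$.

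## 1 Introduction

A property tester reads a small part of a large object and decides whether the object has a property or is far from having it [15]. Real data are noisy, so one often wants a *tolerant* tester, which also accepts objects close to the property [24]. For bipartiteness, colorability and other constraint systems, the task is to decide whether the least possible fraction of violated constraints is at most $\varepsilon_1$ or at least $\varepsilon_2$.

A satisfactory tester should meet three requirements.

1. *Fast rate.* When $\varepsilon_2/\varepsilon_1$ is constant, it reads about $1/\varepsilon_2$ variables, as non-tolerant testers do.
2. *Full tolerance.* The ratio $\varepsilon_2/\varepsilon_1$ may be arbitrarily close to one.
3. *Generality.* It handles any arity and alphabet.

Additive estimators lack the first property, and non-tolerant testers lack the second.

**Contributions.** We obtain all three.

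1. We prove a relative-error sampling theorem (Theorem 1), which gives tolerant testers for all dense constraint systems (Theorem 2).
2. For bipartiteness we remove all logarithms and prove a matching lower bound against adaptive testers (Theorem 3).
3. We determine the non-tolerant complexity up to a constant, and hence the price of tolerance (Theorem 6).

**Random pivots.** The best coloring of a sample depends on the sample, so it may overfit. We show that a short record of pivots describes all that matters about it.

Randomly pivoted Cholesky (RPCholesky) selects a point with probability proportional to the residual variance of a Gaussian process, and then conditions on that point [10, 11]. We apply a similar rule to the random cost $g_{v,a}$ of giving vertex $v$ the color $a$. The procedure is a proof device, and the tester never runs it.

> **Algorithm 1: Randomly pivoted coloring.** For each vertex $v$, in order of decreasing degree $d_v$:
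> 1. Predict the color $\hat a$ with the smaller conditional expected cost.
> 2. Form the residual $\varrho_v=g_{v,\hat a}-\min_a g_{v,a}$.
> 3. Accept $v$ as a pivot with probability $\min\{1,\varrho_v/(\eta d_v)\}$. Give $v$ the other color if it is accepted, and $\hat a$ otherwise.
> 4. Condition on whether $v$ was accepted.

## 2 Related work

### 2.1 Testing dense instances

**Non-tolerant testing.** About $1/\varepsilon$ vertices suffice to test bipartiteness [2], colorability and satisfiability [5, 27]. For a fixed number of colors, the logarithms were recently removed [30]. Bipartiteness needs $\Omega(\varepsilon^{-2})$ nonadaptive queries and $\Omega(\varepsilon^{-3/2})$ adaptive queries [8]. Gonen and Ron [17] nearly match the adaptive bound on graphs of low degree. Bogdanov and Li [6] obtain a subquadratic tester under the conjecture that the sample stays far from bipartite. Their conjecture is a special case of Theorem 1.

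**Additive estimation.** The classical bound for additive error $\Delta$ is $\tilde O(\Delta^{-4})$ variables [1, 22]. It is now $O(\Delta^{-2})$ for Max-Cut and for fixed arity and alphabet [3, 4]. See [18] for query lower bounds. At a constant ratio $\varepsilon_2/\varepsilon_1$, these estimators read quadratically more variables than ours.

**Tolerant testing.** The closest work is by Ghosh, Mishra, Raychaudhury and Sen [13], who test bipartiteness at ratio $2+\Omega(1)$ with $\tilde O(\varepsilon^{-3})$ queries. Seth [26] treats independent sets at a polylogarithmic ratio.

### 2.2 Randomly pivoted Cholesky and other tools

RPCholesky is due to Chen, Epperly, Tropp and Webber [10]. Epperly and Moreno [11] implement it by rejection sampling and bound its expected residual through a concave recursion. The random form of Step 3 above follows their rejection step. We use conditional expectation and an entropy where they use Gaussian elimination and the trace.

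We also borrow conditioning for rounding [9], greedy responses [22], multiplicative updates [20], offset Rademacher sums [19], and information bounds on selection bias [25]. The lower bound combines locally independent parity constraints [7] with a blow-up in the style of [8]. Section 5 uses random-walk testing [16], the bipartiteness ratio [29], Nash's heat-kernel method [23], and second moments of path intersections [21].

## 3 Theoretical results

### 3.1 Mathematical setting and notation

An *instance* has a set $V$ of $n$ variables, an alphabet $[q]$ with $q\ge2$, and an arity $r\ge 2$. Each $r$-subset $e$ carries a cost table $c_e:[q]^e\to[0,1]$, and a query returns one table. For $S\subseteq V$, put
$$\operatorname{cost}(S)=\min_{x\in[q]^S}\sum_{e\subseteq S}c_e(x),\qquad \operatorname{val}(S)=\operatorname{cost}(S)\Big/\binom{|S|}{r}.$$
*Bipartiteness* is the case $r=q=2$ in which the cost counts monochromatic edges of a simple graph.

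An *$(\varepsilon_1,\varepsilon_2)$-tester* distinguishes $\operatorname{val}(V)\le\varepsilon_1$ from $\operatorname{val}(V)\ge\varepsilon_2$ with probability at least $2/3$. We write $\Delta=\varepsilon_2-\varepsilon_1$. Constants $C$ are absolute, constants $C_r$ depend only on $r$, and both may change between occurrences.

### 3.2 Error bounds for a random sample

**Theorem 1.** *Let $S$ be a uniformly random set of $k$ variables, where $r\le k\le n$. For every $\gamma\in(0,1]$,*
$$\mathbb E\,|\operatorname{val}(S)-\operatorname{val}(V)|\le\gamma\operatorname{val}(V)+\frac{E(k,\gamma)}{k},$$
*where*
$$E(k,\gamma)=\begin{cases}C\gamma^{-15}&\text{for bipartiteness},\\ C_r\gamma^{-1}\log q\,\log(2qk)\log(2k)&\text{for every instance.}\end{cases}$$

**Theorem 2.** *For fixed arity, there is a nonadaptive $(\varepsilon_1,\varepsilon_2)$-tester that reads $\tilde O(\varepsilon_2/\Delta^2)$ variables and makes $\tilde O(\varepsilon_2^2/\Delta^4)$ queries. The hidden factors are polylogarithmic in $q$ and $1/\Delta$.*

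For $\varepsilon_2\le1/2$ and large $n$, the number of variables is optimal up to these factors. To see this, let $c_e\equiv1$ when $e$ meets a hidden random set, and $c_e\equiv0$ otherwise. Each variable then reveals at most one biased coin flip, and $\Omega(\varepsilon_2/\Delta^2)$ flips are needed.

**Theorem 3.** *For every fixed $\gamma>0$, bipartiteness has an $(\varepsilon,(1+\gamma)\varepsilon)$-tester that reads $O(1/\varepsilon)$ vertices and makes $O(\varepsilon^{-2})$ queries. If $\gamma\le1/20$, then every such tester, adaptive or not, needs $\Omega(\varepsilon^{-2})$ queries for small $\varepsilon$ and sufficiently large $n$.*

### 3.3 Reduction to an offset sum and idea of proof

We reach the sample by repeated halving. Let $\xi_v$ be independent uniform signs, and let $T=\{v:\xi_v=-1\}$.

Let $\Omega$ be the set of pairs $\omega=(f,b)$, where $f$ is an $(r-1)$-subset of $V$ and $b\in[q]^f$. Put $w_{v,a}(f,b)=c_{f\cup\{v\}}(a,b)$ if $v\notin f$, and $w_{v,a}(f,b)=0$ otherwise. For $y\in\mathbb R_+^\Omega$, define
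$$g_{v,a}=\langle w_{v,a},y\rangle,\qquad \ell_v=\min_a g_{v,a}.$$

**Proposition 4.** *Let $0<\gamma\le1/2$. There is a vector $y=y(\xi)\ge0$ with $\sum_b y_{f,b}\le2^{r-1}$ for every $f$, such that*
$$(1-\gamma)^r\operatorname{cost}(V)\le2^r\operatorname{cost}(T)+\sum_v(\xi_v-\gamma)\ell_v .$$
*For bipartiteness, $1/4\le y_{u,1}+y_{u,2}\le3/2$ for every vertex $u$.*

**Proposition 5.** *For every such $y(\xi)$, and with suitable constants in $E$,*
$$\mathbb E\sum_v(\xi_v-\gamma)\ell_v\le n^{r-1}E(n,\gamma).$$

The offset sum can be large only if $y$ encodes many of the signs. Each pivot consumes part of a bounded entropy budget, so few pivots suffice to describe the losses $\ell_v$.

For general instances, any pivot with a large residual will do, and we pay a logarithm to name it. For bipartiteness, Algorithm 1 avoids all logarithms. A pivot that is expensive to name is surprising, and conditioning on it makes correspondingly more progress.

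Appendices A–C contain the proofs of Theorems 1–3 and of both propositions.

## 4 Comparison of methods

The table compares bounds for $(\varepsilon,(1+\gamma)\varepsilon)$-testing with $\gamma$, $r$ and $q$ fixed.

| Task | Previous bound | This paper |
|---|---|---|
| Any instance, variables | $O(\varepsilon^{-2})$ [3] | $\tilde O(\varepsilon^{-1})$ |
| Bipartiteness, queries, $\gamma\le 1$ | $O(\varepsilon^{-4})$ [3, 4] | $O(\varepsilon^{-2})$ |
| Bipartiteness, queries, $\gamma>1$ | $\tilde O(\varepsilon^{-3})$ [13] | $O(\varepsilon^{-2})$ |
| Bipartiteness, adaptive lower bound, $\gamma\le1/20$ | $\Omega(\varepsilon^{-3/2})$ [8] | $\Omega(\varepsilon^{-2})$ |

## 5 Application: The price of tolerance

Because Theorem 1 loses no logarithm for bipartiteness, it also yields an optimal non-tolerant tester.

> **Algorithm 2: Search for an odd cycle.**
> 1. Sample a set $S$ of $k=\lceil C/\varepsilon\rceil$ vertices, and put $T_*=C_*k^{3/2}$.
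> 2. For each $j\ge0$ with $2^j\le T_*$, run $\lceil (T_*/2^j)^{6/7}\rceil$ independent walks of $5\cdot2^j$ steps, from uniform starting points in $S$. In one step, pick a uniform vertex of $S$ and move to it if it is adjacent to the current vertex.
> 3. Reject if the traversed edges contain an odd cycle.

**Theorem 6.** *For suitable absolute constants, Algorithm 2 makes $O(\varepsilon^{-3/2})$ queries and always accepts bipartite graphs. It rejects graphs with $\operatorname{val}(V)\ge\varepsilon$ with probability at least $2/3$.*

This matches the $\Omega(\varepsilon^{-3/2})$ lower bound of [8]. With Theorem 3, it shows that tolerance at a fixed ratio of at most $1.05$ costs a factor $\Theta(\varepsilon^{-1/2})$. The proof is in Appendix D.

## 6 Conclusions, limitations, and future work

A sample of about $1/\varepsilon$ variables estimates a value of order $\varepsilon$ to any fixed relative accuracy. For bipartiteness, the resulting query bound is tight.

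Three limitations remain. First, the exponent $15$ is not optimized, and we do not know whether the general bound holds without its logarithms in $k$. Second, the lower bound covers only ratios up to $1.05$, so larger ratios may admit faster adaptive testers. Third, the tolerant testers solve the sampled instance exactly, which takes time exponential in $k$.

## Appendix A. Proof of Theorems 1 and 2 and the upper bound in Theorem 3

**Proof of Proposition 4.** For $z\in\mathbb R_+^{V\times[q]}$, let
$$P(z)=\sum_e\sum_{a\in[q]^e}c_e(a)\prod_{v\in e}z_{v,a_v}.$$
This polynomial is affine in each row $z_v$. Let $x$ be an optimal assignment of $T$, and put $z_{v,a}=2\cdot\mathbf 1[v\in T,\ x_v=a]$. Then $P(z)=2^r\operatorname{cost}(T)$.

For an assignment $x'$ of $V$, put $z'_{v,a}=(1-\gamma)\mathbf 1[x'_v=a]$ and $z^t=(1-t)z+tz'$. Choose $x'$ to minimize
$$\int_0^1\frac{P(z^t)-P((1-t)z)}{t}\,dt .$$
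This expression is affine in each row of $z'$, with gradient $g=\int_0^1\nabla P(z^t)\,dt$. Minimality therefore gives $g_{v,x'_v}=\min_a g_{v,a}$ for every $v$.

Moreover $g_{v,a}=\langle w_{v,a},y\rangle$ with $y_{f,b}=\int_0^1\prod_{u\in f}z^t_{u,b_u}\,dt$, and this $y$ satisfies the stated bounds. Finally,
$$(1-\gamma)^r\operatorname{cost}(V)-P(z)\le P(z')-P(z)=\langle z'-z,g\rangle\le\sum_v\big(1-\gamma-2\cdot\mathbf 1[v\in T]\big)\ell_v .$$
The last sum equals $\sum_v(\xi_v-\gamma)\ell_v$. ∎

**Proof of Theorem 1.** We may assume $k\ge4r$, since otherwise the bound is trivial. Put $\theta=\operatorname{val}(V)$, and let $m_l$ be the expected value of a uniform $l$-subset. Restricting optimal assignments shows that $m_l$ is nondecreasing.

Let $T_j$ contain each variable independently with probability $2^{-j}$, and put $k_j=2^{-j}n$. Conditioning on $|T_j|$ gives
$$\phi_j:=2^{jr}\,\mathbb E\operatorname{cost}(T_j)\Big/\binom nr=\mathbb E\,m_{r+\mathrm{Bin}(n-r,\,2^{-j})}.$$
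Choose $J$ with $k/8<k_J\le k/4$, and set $\gamma_j=\gamma/(2r(J-j)^2)$ for $0\le j<J$.

The function $E$ is nondecreasing in its first argument. For $s,t\ge1$ it satisfies $E(sk,\gamma/t)\le Cs^{1/2}t^{15}E(k,\gamma)$. Apply Propositions 4 and 5 to the instance on $T_j$, and use binomial moment bounds. The result is
$$(1-\gamma_j)^r\phi_j\le\phi_{j+1}+C_rE(k_j,\gamma_j)/k_j .$$
We have $\phi_0=\theta$ and $\sum_j r\gamma_j\le\gamma$. Since $\sum_i2^{-i/2}i^{30}<\infty$, iteration gives
$$\phi_J\ge(1-\gamma)\theta-C_rE(k,\gamma)/k.$$
By Chebyshev's inequality, $\phi_J\le m_k+1/k$. Hence $\theta-m_k\le\gamma\theta+C_rE(k,\gamma)/k$.

Now let $X$ be the normalized cost on $S$ of a fixed optimal assignment of $V$. Then $X\ge\operatorname{val}(S)$ and $\mathbb EX=\theta$. Expand $X^2$ over two independent random $r$-subsets of $S$.

- The subsets overlap with probability at most $r^2/k$, and this case contributes at most $r^2\theta/k$.
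- They are no more likely to be disjoint in $S$ than in $V$, so the disjoint case contributes at most $\theta^2$.

Thus $\mathbb E|X-\theta|\le r\sqrt{\theta/k}\le\gamma\theta+r^2/(\gamma k)$. Combine this with
$$\mathbb E|\operatorname{val}(S)-\theta|\le\mathbb E|X-\theta|+\theta-m_k,$$
and rescale $\gamma$. ∎

**The testers.** Put $\beta=\Delta/(100\varepsilon_2)$. Choose $k$ with $E(k,\beta)/k\le\beta\varepsilon_2$, or take $S=V$ if $n$ is smaller. By Markov's inequality, with probability at least $0.9$,
$$|\operatorname{val}(S)-\theta|\le10\beta(\theta+\varepsilon_2).$$
Then $\operatorname{val}(S)\le\varepsilon_1+\Delta/5$ in the first case, and $\operatorname{val}(S)\ge\varepsilon_2-\Delta/5$ in the second.

For bipartiteness, $k=O_\gamma(1/\varepsilon)$ and we query all pairs in $S$. In general $k=\tilde O(\varepsilon_2/\Delta^2)$, and we query $Ck\log q/(\beta^2\varepsilon_2)$ random $r$-subsets of $S$. By Chernoff's inequality and a union bound over the $q^k$ assignments, with probability at least $0.9$ every normalized cost $x$ is estimated within $\beta(x+\varepsilon_2)$. Compare the least estimate with $(\varepsilon_1+\varepsilon_2)/2$. ∎

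## Appendix B. Proof of Proposition 5

Both parts use the divergence $D(s,t)=s\log(s/t)-s+t\ge0$.

### B.1 General instances

Let $F=\binom n{r-1}$ and $Q=q^{r-1}$. After dividing $y$ by $2^{r-1}F$, we may assume $\sum_by_{f,b}\le1/F$. In particular $\ell_v\le1$. It suffices to prove the bound $C\gamma^{-1}\log Q\,\log(2qn)\log(2n)$.

**Pivoting.** Start from the estimate $\hat y\equiv1/(FQ)$, so that $\sum_\omega D(y_\omega,\hat y_\omega)\le1+\log Q$. Run stages $s=1,\dots,L$, where $L=\lceil\log_2n\rceil$.

In stage $s$, suppose some $w=w_{v,a}$ has $|\sqrt g-\sqrt{\hat g}|>2^{-s}$, where $g=\langle w,y\rangle$ and $\hat g=\langle w,\hat y\rangle$. Pivot on it by the update
$$\hat y_\omega\leftarrow\hat y_\omega(1+\beta w(\omega)),\qquad \beta=\pm2^{-s}/\sqrt{\hat g},$$
where the sign is that of $g-\hat g$. Note that $\beta>-1$. The stage ends when no such pivot remains.

Concavity gives $\log(1+\beta w)\ge w\log(1+\beta)$. So a pivot lowers the total divergence by at least
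$$g\log(1+\beta)-\beta\hat g\ \ge\ \hat g\big[(1+\beta)^2\log(1+\beta)-\beta\big]\ \ge\ \hat g\beta^2=4^{-s}.$$
If stage $s$ has $n_s$ pivots, then $\sum_s4^{-s}n_s\le1+\log Q$.

**Chaining.** Let $\hat\ell_v^s$ be the loss computed from $\hat y$ after stage $s$. Put $f^0=0$ and $f_v^s=\big((\hat\ell_v^s)^{1/2}-2^{-s}\big)_+^2$. Then
$$0\le\ell_v-f_v^s\le2^{2-s}\sqrt{\ell_v}.$$
With $R=\sum_v\ell_v$, we obtain $\|f^s-f^{s-1}\|_2\le2^{3-s}\sqrt R$ and $\|\ell-f^L\|_1\le4\sqrt R$.

The vector $u=f^s-f^{s-1}$ is determined by a word of length $m_s=s+n_1+\dots+n_s$. Its alphabet has $2qn+1$ letters, namely the signed pivots and a stage separator. Put $\kappa=\log(4qn+2)$.

Hoeffding's inequality and a union bound over all words give a random variable $t\ge0$, with $\mathbb Et\le1$, such that
$$\langle\xi,u\rangle\le\|u\|_2\sqrt{2(m\kappa+t)}$$
for every word, where $m$ is its length and $u$ is its vector. Since $\sum_s4^{-s}m_s\le C\log Q$, Cauchy–Schwarz gives
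$$\langle\xi,\ell\rangle\le C\sqrt{RL(\kappa\log Q+t)}\le\gamma R+CL(\kappa\log Q+t)/\gamma .$$
Take expectations. ∎

### B.2 Bipartiteness

Double $y$, so that $1/2\le y_{u,1}+y_{u,2}\le3$. We have $g_{v,a}=\sum_{u\sim v}y_{u,a}$, and so
$$d_v/2\le g_{v,1}+g_{v,2}\le3d_v.$$
Discard isolated vertices and number the others so that $d_1\ge d_2\ge\cdots$.

Run Algorithm 1 with $\eta=\gamma/12$, using independent randomness for acceptance. Let $b_v$ be the acceptance bit, $\alpha_v$ the acceptance probability in step 3, and $a_v$ the assigned color. Put $\mathcal F_v=\sigma(b_1,\dots,b_v)$ and $\lambda_v=g_{v,a_v}$.

**The assigned colors are nearly optimal.** If $b_v=1$, then $\lambda_v=\ell_v$. If $b_v=0$ and $\varrho_v>0$, then $\varrho_v<\eta d_v$ and $\lambda_v\ge d_v/4$. In all cases $0\le\lambda_v-\ell_v\le4\eta\lambda_v$, so
$$(\xi_v-\gamma)\ell_v\le(\xi_v-\gamma/2)\lambda_v.\tag{1}$$

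**One pivot step.** Let $\bar y^v=\mathbb E[y\mid\mathcal F_v]$, and define the gain
$$G_v=\sum_{u,a}\mathbb E\big[D(\bar y^v_{u,a},\bar y^{v-1}_{u,a})\mid\mathcal F_{v-1}\big].$$
The expected gains are increments of $\sum_{u,a}\mathbb E[\bar y_{u,a}\log\bar y_{u,a}]$. Since $-1/e\le t\log t\le3\log3$ on $[0,3]$, we have $\sum_v\mathbb EG_v\le8n$.

Fix $v$, condition on $\mathcal F_{v-1}$, and drop the subscript $v$. Let $g$ be the cost of the predicted color and $g'$ the cost of the other. Their means satisfy $\bar g\le\bar g'$. Let $p=\mathbb E\alpha$, and assume $p>0$. Let $g_*$ and $g_*'$ be the means given acceptance. The log-sum inequality gives
$$G\ge p\,[D(g_*,\bar g)+D(g_*',\bar g')].$$
We have $g_*\ge d/4$. Because acceptance is weighted by the residual,
$$g_*-g_*'=\frac{\mathbb E[\alpha\varrho]}{p}\ge\frac{\eta d\,\mathbb E\alpha^2}{p}\ge\eta dp .$$
The inequality $D(s,t)\ge(s-t)^2/(2\max\{s,t\})$ now yields
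$$G\ge\eta^2p^3d/12.\tag{2}$$

Put $\delta=\gamma^2/768$ and $\mathsf h(p)=p\log(e/p)\le1$. Suppose first that $p\le\delta^2/e$. Use $D(s,t)\ge\beta s-e^\beta t$ with $e^\beta=\delta/p$ to get
$$G\ge\tfrac14dp\log(\delta/p)-\delta\bar g\ge\tfrac18d\,\mathsf h(p)-\delta\bar g.$$
If instead $p>\delta^2/e$, use (2). In both cases
$$d\,\mathsf h(p)\le C\gamma^{-14}G+8\delta\bar g .$$

Let $\mathcal J=\sum_vd_v\,\mathbb E\,\mathsf h(p_v)$ and $R=\sum_v\mathbb E\lambda_v$. We have $g\le\lambda+3db$ and $p\le\mathsf h(p)$. Summing over $v$ gives $\mathcal J\le C\gamma^{-14}n+8\delta(R+3\mathcal J)$, and hence
$$\mathcal J\le C\gamma^{-14}n+16\delta R.\tag{3}$$

**The pivots barely bias the signs.** Let $\mathcal G_v=\sigma(b_{\le v},\xi_{<v})$ and $\mu_v=\mathbb E[\xi_v\mid\mathcal G_v]$. Let $\iota_v=I(\xi_v;b_{\le v}\mid\xi_{<v})$ denote conditional mutual information. Pinsker's inequality gives $\mathbb E\mu_v^2\le2\iota_v$.

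The function $\mathsf h$ dominates the binary entropy. So for every $w$, the chain rule gives
$$\sum_{v\le w}\iota_v\le I(\xi_{\le w};b_{\le w})\le H(b_{\le w})\le\sum_{v\le w}\mathbb E\,\mathsf h(p_v).$$
The degrees are nonincreasing, so summation by parts gives $\sum_vd_v\iota_v\le\mathcal J$.

Put $\gamma'=\gamma/4$ and $W_{u,a}=\sum_{v\sim u}(\xi_v-\gamma')\mathbf 1[a_v=a]$. We have
$$\xi_v-\gamma'\le(\xi_v-\mu_v-\gamma'/2)+\mu_v^2/(2\gamma').$$
Let $M$ be the contribution of the first bracket to $W_{u,a}$. The color $a_v$ is $\mathcal G_v$-measurable, so Hoeffding's lemma gives $\mathbb Ee^{\gamma'M}\le1$. Hence $\mathbb EM_+\le1/\gamma'$, and
$$\mathbb E\sum_v(\xi_v-\gamma')\lambda_v=\mathbb E\sum_{u,a}y_{u,a}W_{u,a}\le3\sum_{u,a}\mathbb E(W_{u,a})_+\le\frac{12}{\gamma}(2n+\mathcal J).$$
By (1) and (3), the expected offset sum is at most
$$Cn\gamma^{-15}+(192\delta/\gamma-\gamma/4)R=Cn\gamma^{-15}.\qquad ∎$$

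## Appendix C. Proof of the lower bound in Theorem 3

**Parity constraints.** Let $D=10^4$ and $N=\lfloor1/(2D\varepsilon)\rfloor$. A *literal* is a pair $(i,s)\in[N]\times\{\pm1\}$, with variable $i$ and sign $s$. Draw $DN$ independent uniform 4-tuples of literals. For large $N$, the following statements hold.

1. With probability $1-o(1)$, every $\pm1$ coloring of the literals gives at least $0.49DN$ tuples the color product $+1$. Indeed, a fixed coloring with mean $\mu$ gives this product with probability $(1+\mu^4)/2\ge1/2$. Hoeffding's inequality bounds the total failure probability by $4^Ne^{-2N}$.
2. Let $\beta=1/(8e^3D)$. With probability $1-o(1)$, any $s\le\beta N$ tuples involve more than $2s$ variables. Indeed, the failure probability for a given $s$ is at most $\binom{DN}s\binom N{2s}(2s/N)^{4s}\le(4e^3Ds/N)^s$.
3. Delete every tuple that repeats a variable, shares two variables with another tuple, or contains a variable occurring in more than $D'=10^5D$ tuples. By Markov's inequality, at most $0.01DN$ tuples are deleted, with probability at least $0.9$.

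Fix the variables of the tuples so that statements 2 and 3 hold, and statement 1 holds with probability at least $0.99$ over the signs. Let $M$ tuples remain.

In the *far distribution*, the signs are independent and uniform. In the *close distribution*, draw a uniform $x\in\{\pm1\}^N$. Then draw each tuple's signs uniformly, subject to the product of its four values $s\,x_i$ being $-1$.

By statement 2, every nonempty set of at most $\beta N$ remaining tuples has a variable that occurs exactly once. Their incidence vectors are therefore independent over $\mathbb F_2$. So the signs of any $\beta N$ tuples have the same law under both distributions.

**The graphs.** Form a graph $B$ on the literals and two auxiliary nodes per tuple. For each tuple, join its four literals to one another and to its two auxiliary nodes. These gadgets are edge-disjoint.

With the auxiliary nodes colored optimally, a gadget has $5$ monochromatic edges if its color product is $-1$, and $6$ otherwise. Thus $\operatorname{cost}(B)=5M$ in the close case. In the far case, $\operatorname{cost}(B)\ge5.48M$ with probability at least $0.99$.

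Add isolated nodes until the node count $K=\Theta(N)$ satisfies $10M/K^2\in[0.97\varepsilon,0.99\varepsilon]$. Give each of $n$ vertices an independent uniform label in $B$, and join two vertices when their labels are adjacent.

Some optimal coloring is constant on each label class. So the value tends in probability to $2\operatorname{cost}(B)/K^2$ as $n\to\infty$. This limit is at most $0.99\varepsilon$ in the close case and exceeds $1.06\varepsilon$ in the far case.

**Queries.** Let $\bar B$ be the union of the graphs $B$ over all choices of signs. Its maximum degree is at most $d_0=8D'$. Call a query a *hit* if its two labels are adjacent in $\bar B$.

Strengthen the oracle as follows. A vertex is *exposed* once it takes part in a hit, or in $\lfloor K/(2d_0)\rfloor$ queries. On exposure, the oracle reveals the vertex's label and the signs of the at most $D'$ tuples that can involve that label. This information determines every answer.

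Condition on the transcript, the signs, and the labels of all other vertices. The label of an unexposed vertex is then uniform on at least $K/2$ nodes. So a query involving that vertex is a hit with probability at most $2d_0/K$. Hence $t$ queries expose $O(t/K)$ vertices in expectation.

If $t\le cN^2$ for a small constant $c$, then with probability at least $0.99$ at most $\beta N$ tuples are revealed. Until that limit is exceeded, the two transcripts have the same law. Their total variation distance is therefore at most $0.01$. A tester must make $\Omega(N^2)=\Omega(\varepsilon^{-2})$ queries. ∎

## Appendix D. Proof of Theorem 6

The query count is a geometric sum of order $T_*$, and bipartite graphs are never rejected.

Suppose $\operatorname{val}(V)\ge\varepsilon$. We may assume $n\ge k$, by running the algorithm on a blow-up of the graph, which at worst halves the value. By Theorem 1, $\operatorname{cost}(S)\ge3k$ with probability at least $0.9$. From now on, work in such a graph $G$ on $k$ vertices.

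### D.1 An expanding subgraph

There is a nonempty vertex set $H$, of size $m$, such that with $h=(k/m)^{2/3}\ge1$,
$$\sum_{uv\in E(H)}|\sigma_u+\sigma_v|\ge h\,|\operatorname{supp}\sigma|\qquad\text{for all }\sigma\in\{0,\pm1\}^H.\tag{4}$$
Otherwise, repeatedly take a violating $\sigma$ on the remaining vertices. Color its support by $\sigma$, delete the edges counted in (4), and remove the support. This makes $G$ bipartite by deleting fewer than $k^{2/3}\sum_{j\le k}j^{-2/3}\le3k$ edges, a contradiction.

Let $Q$ be the signless Laplacian of $G[H]$, with quadratic form $\mathcal E(f)=\sum_{uv\in E(H)}(f_u+f_v)^2$. By (4), $Q$ is invertible.

**Lemma 7.** *There is an absolute constant $C_0\ge1$ such that $\operatorname{tr}Q^{-2}\le C_0m/h^2$.*

*Proof.* Degrees in this proof are taken in $G[H]$. We first show that $\|f\|_1\le1$ implies
$$\|f\|_2^2\le \frac{C\mathcal E(f)}h+C\sqrt{\frac{\mathcal E(f)\Psi(f)}h},\qquad\Psi(f)=\sum_v\min\Big\{d_vf_v^2,\frac{|f_v|}{d_v}\Big\}.\tag{5}$$

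For $0\le a<b$, let $f^{a,b}=\operatorname{sign}(f)\min\{(|f|-a)_+,b-a\}$. These truncations are odd and nondecreasing functions of $f$. Their energies over disjoint intervals therefore sum to at most $\mathcal E(f)$.

Fix $t>0$ with $\nu=\#\{v:|f_v|\ge t\}\ge1$, and give each vertex the charge $\min\{d_v/\nu,1/d_v\}$. Suppose that $t/2\le a<b\le t$ and that $I=\{v:a<|f_v|<b\}$ has total charge at most $1/8$. Put
$$w=b-a,\quad g=f^{a,b},\quad\sigma=\operatorname{sign}(f)\,\mathbf 1[|f|>(a+b)/2],\quad\phi=|g-w\sigma|.$$
Then $\phi$ is supported on $I$, it is at most $w/2$, and $|\phi_u-\phi_v|\le|g_u+g_v|$.

Let $I_1=\{v\in I:d_v^2\ge\nu\}$. At most $\nu/8$ edges meet $I\setminus I_1$. The graph is simple, so the edges inside $I_1$ contribute at most $(\sum_{I_1}\phi_v)^2\le\frac18\sum_v d_v\phi_v^2$ to $2\sum_{uv}\phi_u\phi_v$. Hence
$$\sum_vd_v\phi_v^2=\sum_{uv}(\phi_u-\phi_v)^2+2\sum_{uv}\phi_u\phi_v\le\mathcal E(g)+\tfrac18\sum_vd_v\phi_v^2+\tfrac1{16}\nu w^2 .$$
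By (4), $h\nu w^2\le\mathcal E(w\sigma)\le2\mathcal E(g)+4\sum_v d_v\phi_v^2$. The two inequalities give $h\nu w^2\le10\,\mathcal E(g)$.

Let $\chi$ be the total charge of the vertices with $t/2<|f_v|\le t$. Split $[t/2,t]$ greedily into at most $1+8\chi$ intervals of the above kind. Cauchy–Schwarz gives
$$t^2\nu\le40(1+8\chi)\,\mathcal E_t/h,\qquad\mathcal E_t=\mathcal E(f^{t/2,t}).$$
Since $t\nu\le1$, we have $t^2\nu\chi\le4\Psi_t$, where $\Psi_t$ is the part of $\Psi(f)$ from these vertices. Therefore $t^2\nu\le C\mathcal E_t/h+C\sqrt{\mathcal E_t\Psi_t/h}$. Summing over dyadic $t$ proves (5).

The columns of $K_s=e^{-sQ}$ have $\ell_1$ norm at most one. Apply (5) to each column and sum:
$$\operatorname{tr}K_{2s}\le\frac Ch\operatorname{tr}(QK_{2s})+C\sqrt{\frac{\operatorname{tr}(QK_{2s})\,\psi(s)}h},\qquad\psi(s)=\sum_v\min\{d_vK_{2s}(v,v),1/d_v\}.$$
Put $\beta_v=Q^{-2}(v,v)=4\int_0^\infty sK_{2s}(v,v)\,ds$ and $B=\sum_v\beta_v$. Splitting the $v$th integral at $s=d_v\sqrt{\beta_v}/2$ gives $\int_0^\infty\psi\le\sum_v\sqrt{\beta_v}\le\sqrt{mB}$.

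Multiply the displayed inequality by $s$ and integrate. Use Cauchy–Schwarz, together with $\operatorname{tr}Q^{-1}\le\sqrt{mB}$ and $\int_0^\infty s^2\operatorname{tr}(QK_{2s})\,ds=B/4$. This gives
$$B\le C\sqrt{mB}/h+C\sqrt{B/h}\,(mB)^{1/4}.$$
So $x=h\sqrt{B/m}$ satisfies $x\le C+C\sqrt x$, and $x$ is bounded. ∎

### D.2 Two walks close an odd cycle

Consider the walk of Algorithm 2 on $G$. Let $R$ be its transition matrix between successive visits to $H$. This matrix is symmetric and stochastic. Define $\tilde R$ in the same way, with a factor $-1$ for each move along an edge.

Ignore the components that miss $H$. Then $k(I-\tilde R)$ is the Schur complement onto $H$ of the signless Laplacian of $G$. The variational formula for Schur complements gives $k(I-\tilde R)\succeq Q$.

Put $\tau^2=8C_0k^2m/h^2$, so that $\tau\ge2$. Kill the walk with probability $1/\tau$ after each visit to $H$. Its unsigned and signed Green matrices are
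$$\Gamma=(I-(1-1/\tau)R)^{-1},\qquad\tilde\Gamma=(I-(1-1/\tau)\tilde R)^{-1}.$$
We have $0\prec\tilde\Gamma\preceq2kQ^{-1}$, so Lemma 7 gives $\|\tilde\Gamma\|_F^2\le\tau^2/2$. The columns of $\Gamma$ sum to $\tau$, so $B(x):=\sum_v\Gamma(v,x)^2\ge\tau^2/m$.

Run two independent killed walks from one uniform vertex of $H$. Let $Z$ count the pairs of visits, one from each walk, that are made to the same $x\in H$ after move counts of opposite parity. Give each such pair the weight $1/B(x)$. Then
$$\mathbb EZ=\frac1m\sum_{v,x}\frac{\Gamma(v,x)^2-\tilde\Gamma(v,x)^2}{2B(x)}\ge\frac14 .$$
For one walk from $v$, the expected product of the visit counts at $x$ and $y$ is at most $(\Gamma(v,x)+\Gamma(v,y))\Gamma(x,y)$. Hence
$$\mathbb EZ^2\le\frac4m\sum_{v,x,y}\frac{\Gamma(v,x)^2\,\Gamma(x,y)^2}{B(x)B(y)}=4 .$$
Thus $\mathbb P(Z>0)\ge1/64$, and on this event the two walks contain an odd cycle.

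Let $N=\lceil6\tau\rceil$. A killed walk makes more than $N$ returns to $H$ with probability below $1/400$. So two unkilled walks, each run until its $N$th return, contain an odd cycle with probability at least $1/100$.

### D.3 Finding the right time scale

Let $(X_t)_{t\in\mathbb Z}$ be the stationary walk on $G$. When $X_t\in H$, follow the walk for $N$ returns forward and $N$ returns backward. Call $t$ *$j$-good* if this segment contains an odd cycle and the longer of its two durations lies in $[2^j,2^{j+1})$.

Let $p_j$ be the probability that $0$ is $j$-good, given $X_0\in H$. By reversibility and D.2, $\sum_jp_j\ge1/100$.

Among any $2^j$ consecutive times, at most $N$ visits to $H$ have forward duration at least $2^j$. The same holds backward, so at most $2N$ of these times are $j$-good. The expected number of $j$-good times among them is $2^j\rho p_j$, where $\rho=m/k$. A walk of $5\cdot2^j$ steps therefore finds an odd cycle with probability
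$$\pi_j\ge2^j\rho p_j/(2N).$$

Put $M=k^{3/2}$. Then $M\rho^{7/6}\le N\le C_1M\rho^{7/6}$ for an absolute constant $C_1$. Since $\pi_j\le1$ and $\rho\le1$, we have $p_j\le2C_1M/2^j$. For $C_*\ge800C_1$, the scales with $2^j\le T_*$ thus carry total mass at least $1/200$.

Finally, $p_j>0$ forces $2^{j+1}>N$, and so $\rho^{1/6}\le(2^{j+1}/M)^{1/7}$. Consequently
$$\pi_j\ge\frac{p_j}{4C_1}\Big(\frac{2^j}M\Big)^{6/7}.$$
All the walks of Algorithm 2 fail with probability at most $\exp(-C_*^{6/7}/(800C_1))$. This is below $0.1$ for large $C_*$. ∎

## References

Background on the model and its open problems is in [12, 14]. Gadget reductions from parity constraints are studied in [28].

1. N. Alon, W. Fernandez de la Vega, R. Kannan, M. Karpinski. Random sampling and approximation of MAX-CSPs. *JCSS*, 2003.
2. N. Alon, M. Krivelevich. Testing $k$-colorability. *SIAM J. Discrete Math.*, 2002.
3. X. Bei, W. Wu. The optimizer's windfall: bounding hindsight gain under random restrictions. arXiv:2611.03468.
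4. I. Bender, R. Krauthgamer. Optimal sample complexity for Max-Cut. arXiv:2611.03205.
5. E. Blais, C. Seth. New graph and hypergraph container lemmas with applications in property testing. *STOC*, 2024.
6. A. Bogdanov, F. Li. A better tester for bipartiteness? arXiv:1011.0531.
7. A. Bogdanov, K. Obata, L. Trevisan. A lower bound for testing 3-colorability in bounded-degree graphs. *FOCS*, 2002.
8. A. Bogdanov, L. Trevisan. Lower bounds for testing bipartiteness in dense graphs. *CCC*, 2004.
9. B. Barak, P. Raghavendra, D. Steurer. Rounding semidefinite programming hierarchies via global correlation. *FOCS*, 2011.
10. Y. Chen, E. Epperly, J. Tropp, R. Webber. Randomly pivoted Cholesky. arXiv:2207.06503.
11. E. Epperly, E. Moreno. Kernel quadrature with randomly pivoted Cholesky. *NeurIPS*, 2023.
12. E. Fischer, I. Newman. Testing versus estimation of graph properties. *SIAM J. Comput.*, 2007.
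13. A. Ghosh, G. Mishra, R. Raychaudhury, S. Sen. Tolerant bipartiteness testing in dense graphs. arXiv:2204.12397.
14. O. Goldreich. *Introduction to Property Testing*. Cambridge University Press, 2017.
15. O. Goldreich, S. Goldwasser, D. Ron. Property testing and its connection to learning and approximation. *JACM*, 1998.
16. O. Goldreich, D. Ron. A sublinear bipartiteness tester for bounded degree graphs. *Combinatorica*, 1999.
17. M. Gonen, D. Ron. On the benefits of adaptivity in property testing of dense graphs. *RANDOM*, 2007.
18. S. He. Testing MAX-CUT in the adjacency matrix model: tight non-adaptive bounds and a cubic adaptive lower bound. arXiv:2611.00682.
19. T. Liang, A. Rakhlin, K. Sridharan. Learning with square loss: localization through offset Rademacher complexity. *COLT*, 2015.
20. N. Littlestone. Learning quickly when irrelevant attributes abound. *Machine Learning*, 1988.
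21. R. Lyons, Y. Peres, O. Schramm. Markov chain intersections and the loop-erased walk. *Ann. Inst. H. Poincaré*, 2003.
22. C. Mathieu, W. Schudy. Yet another algorithm for dense Max Cut: go greedy. *SODA*, 2008.
23. J. Nash. Continuity of solutions of parabolic and elliptic equations. *Amer. J. Math.*, 1958.
24. M. Parnas, D. Ron, R. Rubinfeld. Tolerant property testing and distance approximation. *JCSS*, 2006.
25. D. Russo, J. Zou. Controlling bias in adaptive data analysis using information theory. *AISTATS*, 2016.
26. C. Seth. A tolerant independent set tester. *STOC*, 2025.
27. C. Sohler. Almost optimal canonical property testers for satisfiability. *FOCS*, 2012.
28. L. Trevisan, G. Sorkin, M. Sudan, D. Williamson. Gadgets, approximation, and linear programming. *SIAM J. Comput.*, 2000.
29. L. Trevisan. Max Cut and the smallest eigenvalue. *STOC*, 2009.
30. B. Xu. An improved bound for testing $k$-colorability. arXiv:2610.31489.
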